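\documentclass[11pt, reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Pro}{\operatorname{Pro}}
\newcommand{\SYT}{\operatorname{SYT}}
\newcommand{\SPP}{\operatorname{SPP}}
\newcommand{\OG}{\operatorname{OG}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Cyclic sieving for shifted double staircases]{Trigonometric Wronskians and cyclic sieving for shifted double staircases}
\author{Claude}
\date{Autonomous unpublished manuscript}

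\begin{abstract}
The lozenge tilings of the free-boundary region attached to a shifted double staircase are counted by a product formula of Hopkins--Lai and Okada. Hopkins conjectured that the factors of this formula also control promotion on the standard tableaux of the same shape, through a cyclic sieving phenomenon. We prove this conjecture for every shifted double staircase. The main tool is a new reality theorem of Shapiro--Shapiro type: a direct sum of spaces of trigonometric polynomials, twisted by distinct real exponentials, is real whenever its Wronskian has the largest possible number of real zeros. A limit of this theorem identifies the tableaux with a fiber of a finite map between graded affine spaces, and promotion with a rotation. As applications, we obtain 1) the complete orbit structure of promotion and 2) a compactification of the same affine space whose Euler characteristics are the tiling numbers.
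\end{abstract}

\maketitle

\section{Introduction}\label{section1}

Product formulas for lozenge tilings of regions with free boundaries are rare, and the known ones tend to signal further structure in the objects being counted. This paper concerns one such family, the shifted double staircases. We begin with two theorems about these shapes, one enumerative and one dynamical.

We identify a strict partition $\lambda$ with its shifted diagram, whose $i$-th row has $\lambda_i$ boxes and is indented by $i-1$ units. Let $\SPP(m;\lambda)$ be the set of fillings of $\lambda$ by $0,1,\ldots,m$ that weakly decrease along rows and columns. These fillings encode the lozenge tilings of a region $A(m;\lambda)$ with one straight free boundary. Byun's reflection principle \cite{B} expresses the square of their number as a determinant, and his first application of it is to the \textit{shifted double staircase}
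\begin{equation*}
    \lambda^{n,k}\coloneqq(n,n-1,\ldots,1)+(k,k-1,\ldots,1),\qquad n\geq1,\quad 0\leq k\leq n.
\end{equation*}
This shape has $N\coloneqq\binom{n+1}{2}+\binom{k+1}{2}$ boxes. We attach to it the $N$-element multiset\footnote{In general, $\HH$ is not the multiset of shifted hook lengths. For $\lambda^{2,1}=(3,1)$ we have $\HH=\{1,2,2,3\}$, whereas the hook lengths are $1,1,3,4$.}
\begin{equation}\label{eaa}
    \HH\coloneqq\{i+j-1:1\leq i\leq j\leq n\}\cup\{i+j:1\leq i\leq j\leq k\}.
\end{equation}

\begin{thm}[Hopkins--Lai \cite{HL}, Okada \cite{O}]\label{taa}
    For every integer $m\geq0$,
    \begin{equation}\label{eab}
        |\SPP(m;\lambda^{n,k})|=\prod_{h\in\HH}\frac{m+h}{h}.
    \end{equation}
\end{thm}

A \textit{standard tableau} of shape $\lambda$ is a chain $\emptyset=\kappa^0\subset\kappa^1\subset\cdots\subset\kappa^N=\lambda$ of strict partitions with $|\kappa^j|=j$. We write $\SYT(\lambda)$ for the set of these chains. The leading coefficient of the polynomial $|\SPP(m;\lambda)|$ is $|\SYT(\lambda)|/N!$, so \eqref{eab} gives
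\begin{equation}\label{eac}
    |\SYT(\lambda^{n,k})|=N!\Big/\prod_{h\in\HH}h.
\end{equation}
For $0<j<N$, at most two strict partitions lie strictly between $\kappa^{j-1}$ and $\kappa^{j+1}$. Let $\tau_j$ replace $\kappa^j$ by the other one if there are two, and do nothing otherwise. Sch\"utzenberger's \textit{promotion} is the permutation $\Pro\coloneqq\tau_{N-1}\circ\cdots\circ\tau_1$ of $\SYT(\lambda)$ (see \cite{St}). For a typical shape its order is far larger than $N$.

\begin{thm}[Haiman \cite{Ha}]\label{tab}
    The permutation $\Pro^N$ of $\SYT(\lambda^{n,k})$ is the identity.
\end{thm}

Since the same shapes are exceptional in both theorems, one is led to ask the following.
\begin{itemize}
    \item Does the product formula in Theorem \ref{taa} determine the orbits of the cyclic action in Theorem \ref{tab}?
\end{itemize}
Hopkins \cite{Ho} conjectured a precise answer, as part of his program relating order polynomial product formulas to poset dynamics. It takes the form of a cyclic sieving phenomenon in the sense of Reiner, Stanton and White \cite{RSW}. Our main result is that his conjecture is true.

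\begin{thm}\label{tac}
    Let $n\geq1$ and $0\leq k\leq n$. Then
    \begin{equation}\label{ead}
        F(q)\coloneqq\frac{(1-q)(1-q^2)\cdots(1-q^N)}{\prod_{h\in\HH}(1-q^h)}
    \end{equation}
    is a polynomial with nonnegative integer coefficients. For every integer $j$,
    \begin{equation}\label{eae}
        \big|\{T\in\SYT(\lambda^{n,k}):\Pro^j(T)=T\}\big|=F\big(e^{2\pi\ii j/N}\big).
    \end{equation}
\end{thm}

For example, the $58344$ tableaux of shape $\lambda^{5,2}=(7,5,3,2,1)$ form $10$ orbits of size $6$ and $3238$ orbits of size $18$.

For $k=n-1$ and $k=n$ the shape is a shifted trapezoid, and \eqref{eae} follows from Haiman's bijection with rectangular tableaux \cite{Ha} and Rhoades's theorem for rectangles \cite{R}. Purbhoo \cite{P3} gave a geometric proof of Rhoades's theorem using the Wronski map of a Grassmannian. That method also reaches the case $k=0$, through the Wronski map of an orthogonal Grassmannian \cite{P1,P2}, and we claim no novelty there. To our knowledge, the range $1\leq k\leq n-2$ was open. Hopkins's conjectures concern other posets and rowmotion as well (see \cite{HKP} for recent progress), and we do not treat those.

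The obstacle in the remaining range is that there is no homogeneous space to work with. The Schubert variety of $\lambda^{n,k}$ has the right degree, but its grading is by hook lengths, and it lacks the symmetry that turns promotion into a rotation. We replace it by a variety of spaces of functions of the form $p(x)+x\,q(x)$, with $p$ and $q$ trigonometric polynomials. To control its real points we prove the following theorem.

For $d\geq1$, let $T_d$ be the complex span of the $d$ functions $e^{\ii jx}$ with $j=-\frac{d-1}{2},-\frac{d-3}{2},\ldots,\frac{d-1}{2}$. A space of entire functions is \textit{real} if it has a basis of functions that are real on $\R$. Its Wronskian $\Wr$ is defined up to a nonzero constant.

\begin{thm}\label{tad}
    Let $\theta_1,\ldots,\theta_s$ be distinct real numbers. For $1\leq a\leq s$, let $r_a$ and $c_a$ be positive integers, and let $V_a\subset T_{r_a+c_a}$ be a subspace of dimension $r_a$. Put
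    \begin{equation}\label{eaf}
        V=e^{\theta_1x}V_1\oplus\cdots\oplus e^{\theta_sx}V_s,\qquad M=r_1c_1+\cdots+r_sc_s.
    \end{equation}
    If $\Wr(V)$ has $M$ zeros in $[0,2\pi)$, counted with multiplicity, then $V$ is real.
\end{thm}

For $s=1$, the substitution $u=\tan(x/2)$ turns Theorem \ref{tad} into the Shapiro--Shapiro conjecture, proved by Mukhin, Tarasov and Varchenko \cite{MTV1}. They also treated ordinary polynomials twisted by real exponentials \cite{MTV3}. We have not found the general case of Theorem \ref{tad} in the literature.

We use the case $s=2$ in the limit where $\theta_2$ tends to $\theta_1$. This was suggested by the classical factorization of the Schur $P$-function of $\lambda^{n,k}$ into two staircase factors \cite{W}. As in \cite{B}, the free-boundary object is reached through its square: the Wronskians that we meet are perfect squares, and we prove reality at the level of the determinant.

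The remaining sections have the following contents.
\begin{itemize}
    \item In Section \ref{section2}, we show that certain local invariants of $V$ are eigenvalues of Hermitian operators (Lemma \ref{tbc}) and that they determine $V$ (Lemma \ref{tbd}). Theorem \ref{tad} follows.
    \item In Section \ref{section3}, we construct an affine space $X$ graded by $\HH$ and a finite map from $X$ to the monic polynomials of degree $N$. We prove that this map is unramified over polynomials with distinct roots on the unit circle (Theorem \ref{tcd}).
    \item In Section \ref{section4}, we label a fiber by tableaux so that rotation becomes promotion (Theorem \ref{tda}), and we deduce Theorem \ref{tac}.
    \item In Section \ref{section5}, we describe the orbits explicitly and recover the product \eqref{eab} from a compactification of $X$.
\end{itemize}

\section{Accessory parameters and a reality theorem for Wronskians}\label{section2}

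Let $V$ be an $r$-dimensional space of holomorphic functions of a variable $t$, with a chosen basis. For a partition $\kappa$ with at most $r$ parts, let $\Delta^\kappa(t)$ be the determinant whose rows are the derivatives of the basis of orders $\kappa_r,\kappa_{r-1}+1,\ldots,\kappa_1+r-1$. If $\kappa$ has more than $r$ parts, put $\Delta^\kappa=0$. Thus $\Delta^\emptyset=\Wr(V)$. The monic differential operator with kernel $V$ is $D_Vg=\Wr(V,g)/\Wr(V)$. At a simple zero $t_0$ of $\Wr(V)$, we define the \textit{accessory parameter}
\begin{equation}\label{eba}
    \rho\coloneqq\frac{\Delta^{(2)}(t_0)-\Delta^{(1,1)}(t_0)}{2\Delta^{(1)}(t_0)}.
\end{equation}

\begin{lem}\label{tba}
    For every $g$ holomorphic near $t_0$, there is a constant $c$ such that
    \begin{equation}\label{ebb}
        D_Vg=c\Big(\frac{1}{t-t_0}+\rho\Big)+O(t-t_0),
    \end{equation}
    and $c\neq0$ for some $g$. If $z=e^{\ii x}$, then the accessory parameters in the variables $x$ and $z$ at a point $z_0$ satisfy
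    \begin{equation}\label{ebc}
        \rho^{(x)}=\ii\big(z_0\rho^{(z)}+r-\tfrac12\big).
    \end{equation}
\end{lem}
\begin{proof}
    Take $t_0=0$. The vanishing orders of the elements of $V$ at $0$ are $0,1,\ldots,r-2,r$. Hence $g$ is the sum of an element of $V$, a multiple of $g_0=t^{r-1}/(r-1)!$, and a function $g_1=O(t^{r+1})$. We have $\Wr(V,g_1)=O(t^2)$, so $D_Vg_1=O(t)$. With all minors evaluated at $0$,
    \begin{align*}
        \Wr(V)&=\Delta^{(1)}t+\tfrac12\big(\Delta^{(2)}+\Delta^{(1,1)}\big)t^2+O(t^3),\\
        \Wr(V,g_0)&=-\Delta^{(1)}-\Delta^{(2)}t+O(t^2).
    \end{align*}
    Division gives \eqref{ebb} for $g_0$, with $c=-1$. Finally, the monic operator in $x$ is $(\ii z)^r$ times the monic operator in $z$. Expanding \eqref{ebb} in powers of $x-x_0$ gives \eqref{ebc}.
\end{proof}

We need one result on spaces of polynomials. It rests on the work of Mukhin, Tarasov and Varchenko \cite{MTV2}, and we quote it in the form given by Karp and Purbhoo. Here $S^\nu$ is the Specht module and $\chi^\kappa$ is an irreducible character of a symmetric group.

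\begin{thm}[Theorem 1.3 in \cite{KP}]\label{tbb}
    Let $V\subset\C[z]$ have a basis of degrees $\nu_l+r-l$, $1\leq l\leq r$, where $\nu$ is a partition. Scale the basis so that $\Wr(V)=\prod_{b=1}^{|\nu|}(z-\zeta_b)$. Then there is a nonzero $v\in S^\nu$ such that, for all partitions $\kappa$ and all $t\in\C$,
    \begin{equation}\label{ebd}
        \sum_{\substack{J\subseteq\{1,\ldots,|\nu|\}\\|J|=|\kappa|}}\ \prod_{b\notin J}(t-\zeta_b)\sum_{\omega\in S_J}\chi^\kappa(\omega)\,\omega v=\Delta^\kappa(t)\,v.
    \end{equation}
\end{thm}

Now let $V$ be as in \eqref{eaf}, but allow the $\theta_a$ to be complex. Put $r=\sum r_a$ and $z=e^{\ii x}$. Expanding in exponentials, we see that the minors in the variable $x$ have the form
\begin{equation}\label{ebe}
    \Delta^\kappa(x)=e^{(r_1\theta_1+\cdots+r_s\theta_s)x}\,z^{-M/2}P_\kappa(z),\qquad \deg P_\kappa\leq M.
\end{equation}
The coefficients of the polynomial $P_\kappa$ are polynomials in the $\theta_a$, and they are linear in the Pl\"ucker coordinates of each $V_a$. The constant term comes only from the $r_a$ lowest frequencies of each $T_{r_a+c_a}$, and the coefficient of $z^M$ comes only from the $r_a$ highest. We write $P=P_\emptyset$.

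Let $U$ be the representation of $S_M$ induced from the tensor product of the Specht modules of the rectangles with $r_a$ rows and $c_a$ columns. We have $U=\bigoplus U_{\mathbf a}$, where $\mathbf a=(a_1,\ldots,a_M)$ runs over the words containing each letter $a$ exactly $r_ac_a$ times. There is an $S_M$-invariant Hermitian inner product on $U$ for which these summands are orthogonal. Let $s_{jl}$ be the transposition of $j$ and $l$. Let $\Theta_j$ and $\epsilon_{jl}$ act on $U_{\mathbf a}$ by the scalars $\theta_{a_j}$ and $\sgn(a_l-a_j)$. For distinct $z_1,\ldots,z_M$, put\footnote{These are trigonometric Gaudin operators \cite{Ch}. Their self-adjointness below reflects the known unitarity of affine Hecke algebra modules induced from rectangles (see \cite{BM}).}
\begin{equation}\label{ebf}
    H_j\coloneqq\Theta_j+\frac{\ii}{2}\sum_{l\neq j}s_{jl}\Big(\frac{z_j+z_l}{z_j-z_l}+\epsilon_{jl}\Big).
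\end{equation}

\begin{lem}\label{tbc}
    Suppose that $P$ has $M$ distinct nonzero roots $z_j=e^{\ii x_j}$. Let $\rho_j$ be the accessory parameter of $V$ at $x_j$, in the variable $x$. Then $\rho_j$ is an eigenvalue of $H_j$.
\end{lem}
\begin{proof}
    We first treat special values of $\theta$. Suppose that $\theta_a=\ii\gamma_a$, that the numbers $e_a=\gamma_a-(r_a+c_a-1)/2$ are nonnegative integers, and that the intervals $[e_a,e_a+r_a+c_a-1]$ are disjoint. Then $V\subset\C[z]$. Since $P(0)\neq0$ and $\deg P=M$, the vanishing orders of $V$ at $z=0$ are the $r_a$ smallest integers of each interval, and the degrees are the $r_a$ largest. Write the orders as $\mu_l+r-l$ and the degrees as $\nu_l+r-l$. The skew shape $\nu/\mu$ is a disjoint union of the $s$ rectangles, and the top left box of the $a$-th rectangle has content $e_a+r_a-r$.

    In the variable $z$, the Wronskian is a constant multiple of $z^{|\mu|}P(z)$. Index its zeros at the origin by a set $O$, and its other zeros by $1,\ldots,M$. Let $v$ be given by Theorem \ref{tbb}. For $\kappa=\mu$ and $t=0$, only $J=O$ contributes to \eqref{ebd}, and $\Delta^\mu(0)\neq0$. Thus $v$ lies in the $\mu$-isotypic component for $S_O$. Taking $t=z_j$ and $\kappa=(1),(2),(1,1)$, we find that the accessory parameter in the variable $z$ is the eigenvalue on $v$ of
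    \begin{equation*}
        \frac{J_j}{z_j}+\sum_{l\neq j}\frac{s_{jl}}{z_j-z_l},\qquad J_j\coloneqq\sum_{b\in O}s_{jb}.
    \end{equation*}
    Here and below, $l$ runs over $\{1,\ldots,M\}$. This operator commutes with $S_O$, so it acts on $K=\operatorname{Hom}_{S_O}(S^\mu,S^\nu)$. By \eqref{ebc}, the number $-\ii\rho_j$ is an eigenvalue on $K$ of
    \begin{equation}\label{ebg}
        \xi_j+\frac12\sum_{l\neq j}\frac{z_j+z_l}{z_j-z_l}s_{jl},\qquad \xi_j\coloneqq J_j+\frac12\sum_{l\neq j}s_{jl}+r-\frac12.
    \end{equation}

    We next identify $K$ with $U$. Young's seminormal basis of $K$ is indexed by the standard Young tableaux of shape $\nu/\mu$, and $y_j=J_j+\sum_{l<j}s_{jl}$ acts by the content of the box containing $j$. Let $\mathbf a$ be the weakly increasing word. Let $K_0$ be spanned by the tableaux in which each $j$ lies in rectangle $a_j$. As a module for the Young subgroup, $K_0$ is isomorphic to $U_{\mathbf a}$. If $a_j=a$, then on $K_0$ we have
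    \begin{equation*}
        y_j=e_a+r_a-r+\sum_{l<j,\ a_l=a}s_{jl}\qquad\text{and}\qquad\sum_{l\neq j,\ a_l=a}s_{jl}=c_a-r_a.
    \end{equation*}
    The second identity holds because its left side is conjugate to the last Jucys--Murphy element of the $a$-th factor, and a rectangle has only one corner. Substituting, we obtain
    \begin{equation}\label{ebh}
        \xi_j=\gamma_{a_j}+\frac12\sum_{l\neq j}\sgn(a_l-a_j)\,s_{jl}\qquad\text{on }K_0.
    \end{equation}
    Let $\iota:U\to K$ be the $S_M$-map extending $U_{\mathbf a}\cong K_0$. Conjugation by $S_M$ permutes the $\xi_j$, and it permutes the operators $-\ii\Theta_j+\frac12\sum_ls_{jl}\epsilon_{jl}$ in the same way. By \eqref{ebh}, the map $\iota$ therefore intertwines these two families. Its image is stable under $S_M$ and all the $y_j$, so it is all of $K$, by the seminormal form. Since $\dim U=\dim K$, the map $\iota$ is an isomorphism. It carries $-\ii H_j$ to the operator \eqref{ebg}, which proves the lemma for the special values of $\theta$.

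    For general $\theta$, consider the variety of all tuples $(\theta,V_1,\ldots,V_s,z_1,\ldots,z_M)$ satisfying the hypothesis. By \eqref{eba} and \eqref{ebe}, $\det(\rho_j-H_j)$ is a regular function on it. Forgetting the $z_j$ is an \'etale, hence open, map to the product of $\C^s$ with $s$ Grassmannians. The special values are Zariski dense in $\C^s$. Thus the function vanishes on a dense subset, and so it vanishes identically.
\end{proof}

\begin{lem}\label{tbd}
    Let $V$ and $V'$ be spaces of the form \eqref{eaf} with the same $\theta_a$, $r_a$ and $c_a$. Suppose that their polynomials $P$ have the same $M$ distinct nonzero roots, and that their accessory parameters agree at each root. Then $V=V'$.
\end{lem}
\begin{proof}
    We work in the variable $x$. Up to sign, the coefficients of $D_V$ are ratios $P_\kappa/P$. They are rational in $z$, have at most simple poles at the $z_j$, and are regular elsewhere, including at $0$ and $\infty$. Their values at $z=0$ are the coefficients of the operator that kills the lowest exponentials, so these values are the same for $V$ and $V'$.

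    Suppose that $D_V-D_{V'}$ is nonzero, of order $l$, with leading coefficient $b$. Apply it to $g=(x-x_j)^{l+1}$. The result is holomorphic at $x_j$, where its value is $(l+1)!\operatorname{Res}_{x_j}b$. By Lemma \ref{tba}, the result also has the form \eqref{ebb}. Being holomorphic, it has $c=0$, so it vanishes at $x_j$. Hence $b$ has no poles. Since $b$ vanishes at $z=0$, we get $b=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tad}]
    The hypothesis says that $P$ has $M$ roots on the unit circle. Assume first that they are distinct. Then $\Theta_j$ and $s_{jl}$ are Hermitian, and $(z_j+z_l)/(z_j-z_l)$ is purely imaginary. The operator $s_{jl}\epsilon_{jl}$ is skew-Hermitian, because its two Hermitian factors anticommute. Thus $H_j$ is Hermitian, and $\rho_j$ is real by Lemma \ref{tbc}.

    Put $\bar f(x)=\overline{f(\bar x)}$. The conjugate space $\bar V$ again has the form \eqref{eaf}. Its Wronskian has the same zeros $x_j$, and its accessory parameters are $\bar\rho_j=\rho_j$. Lemma \ref{tbd} gives $\bar V=V$, which means that $V$ is real.

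    In general, $(V_1,\ldots,V_s)\mapsto P$ is a morphism from an $M$-dimensional product of Grassmannians to $\mathbb P^M$. It is given by sections of an ample line bundle, so it is finite and therefore open. Hence $V$ is a limit of spaces for which $P$ has $M$ distinct roots on the circle. These spaces are real, and so is $V$.
\end{proof}

\section{Periodic isotropic spaces and their Wronskians}\label{section3}

From now on, $n$ and $k$ are fixed, $\lambda=\lambda^{n,k}$, and $r=n+k$. As before, $z=e^{\ii x}$. We write $R_t$ for the translation $f(x)\mapsto f(x+t)$, which we view as a rotation in $z$.

We first let two twists collide in Theorem \ref{tad}. Choose Laurent polynomials
\begin{align*}
    \phi_b&\in z^b+\operatorname{span}\{z^{-k},\ldots,z^0\},\quad \psi_b\in\operatorname{span}\{z^{-n},\ldots,z^0\}&&(1\leq b\leq k),\\
    f_b&\in z^b+\operatorname{span}\{z^{-n},\ldots,z^0\}&&(k<b\leq n).
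\end{align*}
Their free coefficients form a vector $p\in\C^{2N}$. For small $\theta\in\C$, let $V_\theta(p)$ be the space with basis
\begin{equation}\label{eca}
    \phi_b-\theta\psi_b\ \ (b\leq k),\qquad f_b\ \ (b>k),\qquad \frac{e^{\theta x}-1}{\theta}\,\phi_b+\psi_b\ \ (b\leq k).
\end{equation}
At $\theta=0$, the last functions are $x\phi_b+\psi_b$. For $\theta\neq0$, we have $V_\theta(p)=V_1\oplus e^{\theta x}V_2$. Here $V_1\subset T_{2n+1}$ is spanned by the first $n$ functions, and $V_2\subset T_{2k+1}$ is spanned by the $\phi_b$. This is a space of the form \eqref{eaf} with $M=2N$ (and with $s=1$ if $k=0$). By \eqref{ebe} and continuity at $\theta=0$,
\begin{equation}\label{ecb}
    \Wr(V_\theta(p))=c(\theta)\,e^{k\theta x}z^{-N}P_{\theta,p}(z).
\end{equation}
The top coefficient $c(\theta)$ is computed from the leading terms in \eqref{eca}, so it does not depend on $p$, and $c(0)\neq0$. The polynomial $P_{\theta,p}$ is monic of degree $2N$ and depends holomorphically on $(\theta,p)$.

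\begin{lem}\label{tca}
    (a) We have $P_{0,p}=z^{2N}$ only for $p=0$, and the map $p\mapsto P_{0,p}$ is finite.

    (b) If all roots of $P_{0,p}$ lie on the unit circle, then $V_0(p)$ is real.
\end{lem}
\begin{proof}
    (a) Say that the linear combinations of $z^j$ and $xz^j$ have \textit{frequency} $j$. Choose a basis of $V_0(p)$ whose components of lowest frequency are linearly independent, and let $j_1,\ldots,j_r$ be these frequencies. The component of $\Wr(V_0(p))$ of frequency $\sum j_l$ is the Wronskian of these components, so it is nonzero. If $P_{0,p}=z^{2N}$, it follows that $\sum j_l=N$. The available functions of positive frequency are $z,\ldots,z^n$ and $xz,\ldots,xz^k$. There are exactly $r$ of them, and their frequencies add up to $N$. Hence all $j_l$ are positive, which forces $p=0$.

    The translation $R_t$ multiplies the coefficient of $z^c$ in $\phi_b$, $\psi_b$ or $f_b$ by $e^{-\ii(b-c)t}$, where $b-c>0$. It multiplies the coefficient of $z^{2N-j}$ in $P_{0,p}$ by $e^{-\ii jt}$. So our map is weighted homogeneous with positive weights. Its fiber over the origin is a point, and therefore it is finite.

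    (b) By (a), the point $(0,p)$ is isolated in its fiber under $(\theta,p)\mapsto(\theta,P_{\theta,p})$. This is a holomorphic map between spaces of the same dimension, so it is open near that point. Thus there are nonzero real $\theta_l\to0$ and $p_l\to p$ with $P_{\theta_l,p_l}=P_{0,p}$. The spaces $V_{\theta_l}(p_l)$ are real by Theorem \ref{tad}, and their bases \eqref{eca} converge to that of $V_0(p)$. Hence $V_0(p)$ is real.
\end{proof}

We now introduce an orthogonal structure. Let $\partial=d/dx$, and let $W$ be the $(2r+1)$-dimensional kernel of
\begin{equation*}
    D=\partial\prod_{j=1}^n(\partial^2+j^2)\prod_{j=1}^k(\partial^2+j^2)=\sum_{a\text{ odd}}d_a\partial^a.
\end{equation*}
We have $W=\bigoplus_{|j|\leq n}W_j$, where $W_j$ has basis $z^j,xz^j$ if $0<|j|\leq k$, and basis $z^j$ otherwise. Put $W_\pm=\bigoplus_{\pm j>0}W_j$. For $f,g\in W$, define
\begin{equation}\label{ecc}
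    \langle f,g\rangle\coloneqq\sum_ad_a\sum_{b+c=a-1}(-1)^bf^{(b)}g^{(c)}.
\end{equation}
The derivative of the right side is $fDg+gDf=0$, so \eqref{ecc} is a symmetric bilinear form with constant values. It is real and invariant under translations.

At any point $x_0$, the nonzero elements of $W$ have vanishing orders $0,1,\ldots,2r$. Evaluating \eqref{ecc} at $x_0$ shows that $\langle f,g\rangle$ is zero when the orders of $f$ and $g$ add up to more than $2r$, and nonzero when they add up to exactly $2r$. So the form is nondegenerate, and the filtration by vanishing order at $x_0$ is an orthogonal flag. The operator $\partial$ is skew, and hence so is its nilpotent part $\NN$, given by $\NN(xz^j)=z^j$ and $\NN(z^j)=0$. Also, $W_j$ is orthogonal to $W_l$ unless $j+l=0$.

Let $\OG$ be the variety of $r$-dimensional isotropic subspaces of $W$. For $L\in\OG$, the vanishing orders of $L$ at $x_0$ contain exactly one of $r+j$ and $r-j$ for each $j=1,\ldots,r$. The \textit{shape of $L$ at $x_0$} is the strict partition $\kappa$ whose parts are those $j$ for which $r+j$ occurs. Then
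\begin{equation}\label{ecd}
    \Wr(L)\text{ vanishes at $x_0$ to order exactly }2|\kappa|.
\end{equation}
The spaces of shape $\kappa$ at $0$ form a Schubert cell. Its closure $\Omega_\kappa$ has codimension $|\kappa|$ and consists of the spaces whose shape at $0$ contains $\kappa$. The condition that the shape of $L$ at $x_0$ contains $\kappa$ is closed in the pair $(L,x_0)$.

We call $L$ \textit{periodic} if $R_{2\pi}L=L$. Since $R_{2\pi}=1+2\pi\NN$ on $W$, this is equivalent to $\NN L\subseteq L$. Our main object is
\begin{equation*}
    X\coloneqq\{L\in\OG: L\text{ is periodic and }L\cap(W_-\oplus W_0)=0\}.
\end{equation*}

\begin{lem}\label{tcb}
    The variety $X$ is an affine space of dimension $N$. It has coordinates indexed by $\HH$ such that $R_t$ multiplies the coordinate indexed by $h$ by $e^{-\ii ht}$.
\end{lem}
\begin{proof}
    An $r$-dimensional subspace that meets $W_-\oplus W_0$ trivially is the graph of a map $\phi+\psi$, where $\phi:W_+\to W_0$ and $\psi:W_+\to W_-$. It is isotropic if and only if
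    \begin{equation*}
        \langle\psi v,v'\rangle=\beta(v,v')-\tfrac12\langle\phi v,\phi v'\rangle
    \end{equation*}
    for a skew-symmetric form $\beta$ on $W_+$. The pair $(\phi,\beta)$ identifies this open subset of $\OG$ with $W_+^*\oplus\bigwedge^2W_+^*$, compatibly with translations. Under this identification, $X$ is the kernel of $\NN$, and $R_t$ acts on the kernel by its semisimple part.

    Each $W_j$ is a single Jordan block for $\NN$. So the kernel has one dimension in $W_j^*$ for $1\leq j\leq n$, and one in $\bigwedge^2W_j^*$ for $1\leq j\leq k$. For $i<j$, it has two dimensions in $W_i^*\otimes W_j^*$ if $j\leq k$, and one otherwise. The resulting weights are
    \begin{equation}\label{ece}
        \{i+j:0\leq i<j\leq n\}\cup\{i+j:1\leq i\leq j\leq k\},
    \end{equation}
    and this multiset equals $\HH$.
\end{proof}

If $L$ is periodic, then $R_{2\pi}$ acts on it unipotently, so $\Wr(L)$ has period $2\pi$. It is therefore a Laurent polynomial in $z$, with exponents in $[-N,N]$. The coefficient of $z^N$ is a nonzero multiple of the Pl\"ucker coordinate of $L$ at $W_+$. Thus a periodic $L\in\OG$ lies in $X$ exactly when $z^N\Wr(L)$ has degree $2N$. In that case \eqref{ecd} shows that, up to a constant,
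\begin{equation}\label{ecf}
    \Wr(L)=z^{-N}w_L(z)^2
\end{equation}
for a unique monic polynomial $w_L$ of degree $N$. The coefficients of $w_L$ are polynomials in those of $w_L^2$. We obtain a morphism
\begin{equation*}
    \Phi:X\to\{\text{monic polynomials of degree }N\},\qquad \Phi(L)=w_L.
\end{equation*}
It satisfies $w_{R_tL}(z)=e^{-\ii Nt}w_L(e^{\ii t}z)$. So $\Phi$ is homogeneous if the coefficient of $z^{N-j}$ is given degree $j$.

\begin{lem}\label{tcc}
    (a) The map $\Phi$ is finite. Over the ring generated by the coefficients of $w_L$, the ring $\C[X]$ is free with a homogeneous basis whose degree generating function is $F(q)$. In particular, $\deg\Phi=|\SYT(\lambda)|$.

    (b) If all roots of $w_L$ lie on the unit circle, then $L$ is real.
\end{lem}
\begin{proof}
    We claim that every $L\in X$ has the form $V_0(p)$. For $b\leq k$, the element of $L$ that projects to $xz^b\in W_+$ can be written as $x\phi_b+\psi_b$, with $\phi_b$ and $\psi_b$ as in \eqref{eca}. Its image under $\NN$ is $\phi_b$, so $\phi_b\in L$. For $b>k$, let $f_b\in L$ project to $z^b$. Then $\NN f_b$ lies in $L\cap(W_-\oplus W_0)=0$, so $f_b$ is a Laurent polynomial. This proves the claim, and (b) follows from Lemma \ref{tca} (b).

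    By Lemma \ref{tca} (a), the fiber $\Phi^{-1}(z^N)$ is the single point $W_+$. Hence the $N$ coefficients of $w_L$ form a homogeneous system of parameters of the polynomial ring $\C[X]$, and $\C[X]$ is a finite free module over them. Comparing Hilbert series with the help of Lemma \ref{tcb} gives $F(q)$. The rank is $F(1)$, which equals $|\SYT(\lambda)|$ by \eqref{eac}.
\end{proof}

The next result passes from reality to transversality. The general principle is due to Kummer and Shamovich \cite{KS}, and we include a short argument.

\begin{thm}\label{tcd}
    If $w$ has $N$ distinct roots on the unit circle, then $\Phi$ is a local isomorphism at every point of $\Phi^{-1}(w)$.
\end{thm}
\begin{proof}
    Let $L\in\Phi^{-1}(w)$. Near $w$, write the roots as $e^{\ii x_j}$ and use $\xx=(x_1,\ldots,x_N)$ as coordinates. Let $\xx^0\in\R^N$ correspond to $w$. The open subset of $X$ on which $w_{L'}(0)\neq0$ is stable under conjugation, and $L$ is a real point of it. Choose holomorphic coordinates $u_1,\ldots,u_N$ centered at $L$ in which conjugation is the usual one. The map $\Phi$ commutes with conjugation in these coordinates.

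    On a suitable neighborhood $\mathcal U$ of $L$, the map $\Phi$ is a finite branched covering, and $L$ is the only point of $\mathcal U$ over $w$. Let $G(\xx)$ be the sum of $u_1(L')^2+\cdots+u_N(L')^2$ over the points $L'\in\mathcal U$ above $\xx$, counted with multiplicity. This function is holomorphic, and $G(\xx^0)=0$. For real $\xx$ all these $L'$ are real, by Lemma \ref{tcc} (b), so $G(\xx)\geq0$. Hence $G(\xx)=O(|\xx-\xx^0|^2)$. It follows that
    \begin{equation*}
        |u(L')|\leq C\,|\xx(L')-\xx^0|
    \end{equation*}
    for all real $L'$ near $L$. The Jacobian of $\Phi$ at $L$ is a real matrix, and this inequality shows that it is invertible.
\end{proof}

So far the shape $\lambda$ has entered only through \eqref{eac}. It appears geometrically through the reflection $x\mapsto-x$.

\begin{lem}\label{tce}
    There is a point $L_*\in X$ whose shape at $0$ is $\lambda$. It satisfies $w_{L_*}=(z-1)^N$.
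\end{lem}
\begin{proof}
    Let $A$ be the span of $\sin x,\ldots,\sin kx$. Let $B$ be the span of $\sin x,\ldots,\sin nx$ and all even functions in $W$. Then $\NN B\subseteq A\subseteq B$. By \eqref{ecc} at $x=0$, odd functions are orthogonal to even ones. Also, $A\subseteq\operatorname{im}\NN$ is orthogonal to $\ker\NN$. Hence $A$ is orthogonal to $B$.

    The vanishing orders of $A$ at $0$ are $1,3,\ldots,2k-1$. Those of $B$ are $0,2,\ldots,2r$ and $1,3,\ldots,2n-1$. Let $B'\subset B$ consist of the functions vanishing to order greater than $r$. It is isotropic, and its vanishing orders are the numbers $r+j$ with
    \begin{equation*}
        j\in\{1,2,\ldots,n-k\}\cup\{n-k+2,\,n-k+4,\ldots,n+k\}.
    \end{equation*}
    These $n$ values of $j$ are the parts of $\lambda$. Since $2k-1\leq r$, the sum $L_*=A+B'$ is direct. So $L_*$ is a periodic point of $\OG$ of shape $\lambda$ at $0$. By \eqref{ecd}, the polynomial $z^N\Wr(L_*)$ is divisible by $(z-1)^{2N}$. Thus it has degree $2N$, and both claims follow.
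\end{proof}

\section{Rotation of a fiber and promotion of tableaux}\label{section4}

The goal of this section is the following statement.

\begin{thm}\label{tda}
    There is a bijection $\Phi^{-1}(z^N-1)\to\SYT(\lambda)$ under which $R_{2\pi/N}$ corresponds to $\Pro$.
\end{thm}

We label the points of a fiber by letting consecutive roots collide, following the idea used for Grassmannians by Purbhoo \cite{P3} and Speyer \cite{Sp}. We then show that the labeling is bijective and that it obeys the local rule of promotion.

For $\xx\in\R^N$, put $x_0=x_N-2\pi$ and $x_{N+1}=x_1+2\pi$, and let $w_\xx=\prod_{j=1}^N(z-e^{\ii x_j})$. Consider the convex set
\begin{equation*}
    C\coloneqq\{\xx:x_1<x_2<\cdots<x_N<x_{N+1}\}.
\end{equation*}
A \textit{sheet} is a continuous map $\sigma:C\to X$ with $\Phi(\sigma(\xx))=w_\xx$. By Theorem \ref{tcd}, there are exactly $\deg\Phi$ sheets, and for each $\xx\in C$ they pass bijectively through the points of $\Phi^{-1}(w_\xx)$.

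Every sheet extends continuously to the closure $\overline C$. Indeed, the intersection of $C$ with a small ball around a boundary point is connected. As $\Phi$ is proper with finite fibers, the image of this set under $\sigma$ stays close to a single point of the limiting fiber. All values of a sheet on $\overline C$ are real, by Lemma \ref{tcc} (b).

For $1\leq i\leq j\leq N$, let
\begin{equation*}
    C_{i,j}\coloneqq\{\xx\in\overline C:x_{i-1}<x_i=\cdots=x_j<x_{j+1}\}.
\end{equation*}
On this convex set, the shape of $\sigma(\xx)$ at $x_i$ has size $j-i+1$, by \eqref{ecd} and \eqref{ecf}. The shape can only grow in a limit, so it is locally constant, and hence constant. We denote it by $\kappa_{i,j}=\kappa_{i,j}(\sigma)$, and we put $\kappa_{i,i-1}=\emptyset$. Passing to limits also gives $\kappa_{i,j}\subset\kappa_{i,j+1}$ and $\kappa_{i,j}\subset\kappa_{i-1,j}$. Thus
\begin{equation*}
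    T(\sigma)\coloneqq(\emptyset\subset\kappa_{1,1}\subset\kappa_{1,2}\subset\cdots\subset\kappa_{1,N})
\end{equation*}
is a standard tableau of some shifted shape.

\begin{lem}\label{tdb}
    The map $\sigma\mapsto T(\sigma)$ is a bijection from the set of sheets to $\SYT(\lambda)$.
\end{lem}
\begin{proof}
    There are $|\SYT(\lambda)|$ sheets, by Lemma \ref{tcc} (a). So it is enough to show that every chain $\kappa^0\subset\cdots\subset\kappa^N=\lambda$ in $\SYT(\lambda)$ equals $T(\sigma)$ for some $\sigma$.

    For $j=N,N-1,\ldots,1$, we construct a point $\xx^{(j)}$ with
    \begin{equation*}
        0=x_1=\cdots=x_j<x_{j+1}<\cdots<x_N<2\pi
    \end{equation*}
    and a space $L^{(j)}\in\Phi^{-1}(w_{\xx^{(j)}})$ of shape $\kappa^j$ at $0$. We start with $\xx^{(N)}=0$ and $L^{(N)}=L_*$.

    Given $\xx^{(j+1)}$ and $L^{(j+1)}$, let $Z$ be the set of $L\in X\cap\Omega_{\kappa^j}$ such that $w_L(e^{\ii x_l})=0$ for all $l\geq j+2$. It contains $L^{(j+1)}$. Since $\OG$ is smooth, the dimension of $Z$ at this point is at least $N-j-(N-j-1)=1$. For $L\in Z$,
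    \begin{equation*}
        w_L=(z-1)^j\,(z-c)\prod_{l\geq j+2}(z-e^{\ii x_l})
    \end{equation*}
    for some $c=c(L)$. As $\Phi$ is finite, $c$ is nonconstant on every curve in $Z$ through $L^{(j+1)}$. By the open mapping theorem, for small $b>0$ there is $L^{(j)}\in Z$ close to $L^{(j+1)}$ with $c=e^{\ii b}$. Its shape at $0$ contains $\kappa^j$ and has size $j$, so it equals $\kappa^j$. Let $\xx^{(j)}$ be obtained from $\xx^{(j+1)}$ by changing $x_{j+1}$ to $b$.

    The sheets are continuous and finite in number, and the fibers of $\Phi$ are finite. We may therefore take $b$ so small that every sheet with $\sigma(\xx^{(j)})=L^{(j)}$ also satisfies $\sigma(\xx^{(j+1)})=L^{(j+1)}$. Finally, $\xx^{(1)}$ lies in $C$, so some sheet $\sigma$ passes through $L^{(1)}$. This sheet passes through every $L^{(j)}$, and $T(\sigma)$ is the given chain.
\end{proof}

\begin{lem}\label{tdc}
    Let $1\leq j<N$. If two strict partitions lie strictly between $\kappa_{2,j}$ and $\kappa_{1,j+1}$, then $\kappa_{1,j}\neq\kappa_{2,j+1}$.
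\end{lem}
\begin{proof}
    Write $\mu=\kappa_{2,j}$, $\alpha=\kappa_{1,j}$ and $\nu=\kappa_{1,j+1}$, and let $\alpha'$ be the other intermediate partition. The hypothesis forces $j\geq2$. Choose a point of $C_{1,j+1}$ with $x_1=0$. For small $a,b\geq0$, change $x_1$ to $-a$ and $x_{j+1}$ to $b$, and let $L(a,b)$ be the value of $\sigma$ at the new point. The shape of $L(a,b)$ at $0$ is
    \begin{equation*}
        \nu\ \ (a=b=0),\qquad \alpha\ \ (a=0<b),\qquad \kappa_{2,j+1}\ \ (b=0<a),\qquad \mu\ \ (a,b>0).
    \end{equation*}

    We use the standard local description of a Schubert variety \cite[Lemma A.4]{KL}. Near a point of the cell of $\nu$, the variety $\Omega_\mu$ is the product of that cell with a transversal slice, compatibly with the cells. The two boxes of $\nu/\mu$ are both corners of $\nu$, so they correspond to orthogonal simple roots. The slice is then the plane swept out by two commuting root subgroups. All of this is defined over $\R$. Hence $L(0,0)$ has arbitrarily small neighborhoods in $\Omega_\mu(\R)$ of the form $\mathcal B\times(-\delta,\delta)^2$, with $\mathcal B$ a ball and with coordinates $(u,v)$ on the square, in which the shape at $0$ is
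    \begin{equation*}
        \nu\ \ (u=v=0),\qquad \alpha\ \ (v=0\neq u),\qquad \alpha'\ \ (u=0\neq v),\qquad \mu\ \ (uv\neq0).
    \end{equation*}

    For $L$ in such a neighborhood, $\Wr(L)$ has exactly $2|\nu|$ zeros in a fixed small disc around $x=0$. Their sum $\xi(L)$ is real and continuous in $L$. If $L$ has shape $\alpha$, then by \eqref{ecd} these zeros consist of $2|\alpha|$ zeros at the origin and one double zero elsewhere. So $\xi(L)\neq0$. Consequently, $\xi$ has constant sign on each of the connected sets $\{v=0,\ u>0\}$ and $\{v=0,\ u<0\}$.

    Suppose that $\kappa_{2,j+1}=\alpha$. For small $\varepsilon>0$, consider the path $L(\varepsilon t,\varepsilon-\varepsilon t)$ with $0\leq t\leq1$. Both endpoints have shape $\alpha$, and all other points have shape $\mu$. So $u$ never vanishes on the path, and the two endpoints lie in the same one of the two connected sets. But $\xi=2\varepsilon$ at one endpoint and $\xi=-2\varepsilon$ at the other, a contradiction.
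\end{proof}

\begin{proof}[Proof of Theorem \ref{tda}]
    Given a sheet $\sigma$, define a sheet $\sigma'$ by
    \begin{equation*}
        \sigma'(x_2,\ldots,x_N,x_1+2\pi)=\sigma(x_1,\ldots,x_N).
    \end{equation*}
    Then $\kappa_{1,j}(\sigma')=\kappa_{2,j+1}(\sigma)$ for $j<N$. By Lemma \ref{tdb}, both $T(\sigma)$ and $T(\sigma')$ have shape $\lambda$.

    Apply $\tau_1,\tau_2,\ldots$ to $T(\sigma)$ in turn. By induction, just before $\tau_j$ is applied the chain is
    \begin{equation*}
        \kappa_{2,1}\subset\cdots\subset\kappa_{2,j}\subset\kappa_{1,j}\subset\kappa_{1,j+1}\subset\cdots\subset\kappa_{1,N}.
    \end{equation*}
    Indeed, $\kappa_{2,j+1}$ lies strictly between $\kappa_{2,j}$ and $\kappa_{1,j+1}$, so Lemma \ref{tdc} says that $\tau_j$ replaces $\kappa_{1,j}$ by $\kappa_{2,j+1}$. At the end we obtain $\Pro(T(\sigma))=T(\sigma')$.

    Let $\xx^\circ=(2\pi j/N)_{j=1}^N$, so that $w_{\xx^\circ}=z^N-1$. The path $t\mapsto R_t\sigma(\xx^\circ)$ is a continuous lift of $t\mapsto\xx^\circ-(t,\ldots,t)$, so it stays on the sheet $\sigma$. Taking $t=2\pi/N$ gives
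    \begin{equation*}
        R_{2\pi/N}\,\sigma(\xx^\circ)=\sigma\big(0,\tfrac{2\pi}{N},\ldots,\tfrac{2\pi(N-1)}{N}\big)=\sigma'(\xx^\circ).
    \end{equation*}
    Thus $\sigma(\xx^\circ)\mapsto T(\sigma)$ is the required bijection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tac}]
    By Lemma \ref{tcc} (a), $F(q)$ is the degree generating function of a finite homogeneous basis, so it is a polynomial with nonnegative integer coefficients. This basis restricts to a basis of the coordinate ring of the scheme-theoretic fiber over $z^N-1$. The rotation $R_{-2\pi j/N}$ preserves the fiber, and it multiplies a basis element of degree $e$ by $e^{2\pi\ii je/N}$. Its trace is therefore $F(e^{2\pi\ii j/N})$.

    By Theorem \ref{tcd}, the fiber is reduced. So its coordinate ring is the ring of all functions on a finite set, and the trace is the number of fixed points. By Theorem \ref{tda}, this is the number of tableaux fixed by $\Pro^{-j}$, and hence by $\Pro^j$.
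\end{proof}

The argument does not use Theorem \ref{tab}, which follows from Theorem \ref{tda}.

\section{Applications of Theorems \ref{tac} and \ref{tda}}\label{section5}

We give two applications. The first makes all the fixed point counts explicit, and so determines the number of orbits of each size.

\begin{cor}\label{tea}
    Let $d>1$ divide $N$, and let $\HH_d$ be the multiset of elements of $\HH$ that are divisible by $d$. If $|\HH_d|=N/d$, then $\Pro^{N/d}$ has
    \begin{equation}\label{eea}
        (N/d)!\Big/\prod_{h\in\HH_d}(h/d)
    \end{equation}
    fixed points. Otherwise it has none. For $k\leq n-2$, the first case occurs if and only if $d$ is odd and each of $n$ and $k$ is congruent to $0$ or $-1$ modulo $d$.
\end{cor}
\begin{proof}
    Since $F$ is a polynomial, $|\HH_d|\leq N/d$. If the inequality is strict, then $F(e^{2\pi\ii/d})=0$. If equality holds, then $\Phi$ restricts to a finite homogeneous map between the fixed subspaces of $R_{2\pi/d}$, which both have dimension $N/d$. The degree of this map is \eqref{eea}. Its fiber over $z^N-1$ is a closed subscheme of a reduced finite scheme, so it consists of that many points. Theorem \ref{tda} now gives the first claim.

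    Let $k\leq n-2$. From \eqref{ece} we get
    \begin{equation*}
        |\HH_2|=\Big\lfloor\frac{n^2}{4}\Big\rfloor+\Big\lfloor\frac{(k+1)^2}{4}\Big\rfloor<\frac N2.
    \end{equation*}
    Thus, when $N$ is even, $\Pro^{N/2}$ has no fixed points, and neither does $\Pro^{N/d}$ for any even $d$.

    For odd $d$, put
    \begin{equation*}
        \eta(n)\coloneqq\frac1d\binom{n+1}{2}-\big|\{(i,j):0\leq i<j\leq n,\ d\mid i+j\}\big|.
    \end{equation*}
    The second multiset in \eqref{ece} arises from $\{i+j:0\leq i<j\leq k\}$ by doubling the entries with $i=0$. Hence $N/d-|\HH_d|=\eta(n)+\eta(k)$. When $n$ increases by $d$, both terms of $\eta(n)$ increase by $n+1+(d-1)/2$. So $\eta(n)$ depends only on the residue $b\in\{0,\ldots,d-1\}$ of $n+1$, and it equals
    \begin{equation*}
        \frac{b(b-1)}{2d}\quad\text{if }b\leq\frac{d+1}{2},\qquad\frac{(d-b)(d-b+1)}{2d}\quad\text{otherwise}.
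    \end{equation*}
    This is nonnegative, and it vanishes exactly when $b=0$ or $b=1$.
\end{proof}

The second application returns to the tilings. It shows that the variety responsible for cyclic sieving also carries the whole product \eqref{eab}, and it explains why that product has two parts.

The $2k$-dimensional isotropic space $E=\operatorname{im}\NN$ has the symplectic form $(\NN f,\NN g)\mapsto\langle f,\NN g\rangle$. Let $\widetilde X$ be the variety of pairs $(A,L)$, where $A\subset E$ is Lagrangian and $L\in\OG$ contains $A$. It is a bundle over the Lagrangian Grassmannian of $E$, whose fiber is the orthogonal Grassmannian of the $(2n+1)$-dimensional space $A^\perp/A$. So $\widetilde X$ is smooth, irreducible and projective of dimension $N$. Every such $L$ is periodic, since $\NN(A^\perp)=A$. The map $L\mapsto(\NN L,L)$ embeds $X$ as a dense open subset of $\widetilde X$. Let $\mathcal O(1)$ be the pullback to $\widetilde X$ of the ample generator of the Picard group of $\OG$.

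\begin{prop}\label{teb}
    For every $m\geq0$, the Euler characteristic $\chi(\widetilde X,\mathcal O(m))$ equals the number of lozenge tilings of $A(m;\lambda^{n,k})$.
\end{prop}
\begin{proof}
    View $A$ and $L$ as tautological bundles. We have $E/A\cong A^*$ and $W/A^\perp\cong A^*$. So $A^\perp/A$ has the same class in $K$-theory as $W-E$, and its rational characteristic classes vanish. Moreover,
    \begin{equation*}
        c_1(\mathcal O(1))=\tfrac12c_1\big((L/A)^*\big)+\tfrac12c_1(A^*).
    \end{equation*}
    Apply Riemann--Roch along the fibers, and then on the base. This gives $\chi(\widetilde X,\mathcal O(m))=\chi_1(m)\,\chi_2(m/2)$, where $\chi_1$ and $\chi_2$ are the Hilbert polynomials of the fiber and the base with respect to their ample generators. Weyl's dimension formula for $\operatorname{Spin}_{2n+1}$ and $\operatorname{Sp}_{2k}$ gives
    \begin{equation*}
        \chi_1(m)=\prod_{1\leq i\leq j\leq n}\frac{m+i+j-1}{i+j-1},\qquad\chi_2(m/2)=\prod_{1\leq i\leq j\leq k}\frac{m+i+j}{i+j}.
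    \end{equation*}
    By Theorem \ref{taa}, the product of these is the number of tilings.
\end{proof}

\end{document}
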